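\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The mean-field limit of Navier--Stokes flows with random couplings and Kraichnan's exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

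\begin{abstract}
We study Kraichnan's random coupling model, in which $N$ incompressible viscous flows interact through a fixed Gaussian tensor. We prove that the equations of the direct interaction approximation (DIA) have a unique global solution on the torus, in any dimension, for any viscosity and any homogeneous data of finite energy. We prove that all Leray--Hopf solutions of the model converge as $N\to\infty$, uniformly in time and with exponentially high probability, to independent Gaussian fields governed by these equations. We prove that the DIA has no anomalous dissipation if its spectrum stays uniformly steeper than $k^{-3/2}$ and its velocity covariance is non-degenerate. In particular Kolmogorov's $k^{-5/3}$ spectrum cannot carry an energy cascade in this limit.
\end{abstract}

\noindent{\em AMS Subject Classification (2020)}: 76F02, 76F55, 35Q30, 60K35, 82C44, 46L54

\section{Introduction}
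This paper is about the limit of many copies in Kraichnan's random coupling model of turbulence. Kraichnan \cite{K59} closed the moment hierarchy of the Navier--Stokes equations by two equations for a covariance and a response function, the direct interaction approximation. He derived from them an inertial range spectrum proportional to $k^{-3/2}$, in place of Kolmogorov's $k^{-5/3}$. He later attributed the difference to the way small eddies are swept by large ones \cite{K64}. In \cite{K61} he argued, by summing diagrams, that the DIA becomes exact for $N$ copies of the flow coupled by random coefficients when $N\to\infty$. This model is the usual justification of the DIA. It was developed in \cite{FLB,MW,E94}, and a linear Langevin representation of the DIA was given in \cite{K70,Leith}. To our knowledge there has been no proof of the limit for the Navier--Stokes equations, no global existence theorem for their DIA, and no theorem on the exponent $3/2$.

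The closest rigorous results concern simpler systems. Bardos, Penel, Frisch and Sulem \cite{BPFS} studied the closed equation obtained for the Burgers nonlinearity when the couplings are white in time. In that case there is no memory, and the sweeping effect behind $3/2$ is absent. Guionnet and Mazza \cite{GM} analysed Kraichnan's equation for a linear problem. Ben Arous, Dembo and Guionnet \cite{BDG} derived the equations of the spherical $p$-spin model, which have the structure of the DIA with one real variable per copy; see \cite{DGM} for the connection and \cite{AB} for a recent non-reciprocal extension. For the ordinary equations, Onsager's argument excludes anomalous dissipation for spectra steeper than $k^{-5/3}$ \cite{CET,CCFS,DE}. It says nothing between $k^{-5/3}$ and $k^{-3/2}$.

We prove the limit, the global existence, and the half of the $3/2$ law which corresponds to Onsager's argument. Three features separate the problem from the spin glass case. Each copy has infinitely many degrees of freedom, the nonlinearity loses a derivative, and for $d\ge3$ the system of $N$ copies is not known to be well posed.

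Our approach shares the use of innovations with the method of Faugeras, MacLaurin and Tanr\'e \cite{FMT} for Hopfield networks. They split the random input into its conditional mean given the past and an innovation. They then show that the averaged system is exponentially close to an explicit function of the innovations, in the manner of Sznitman's coupling \cite{Sz}. The limit is a linear non-Markovian Gaussian system, which they solve with Fourier series and Volterra kernels. Our limit theorem takes a similar form. Since there is no thermal noise here, Girsanov's theorem is replaced by sequential Gaussian conditioning, as in Bolthausen \cite{Bo}. The innovations are then indexed by binary trees. Such trees go back to Wyld \cite{Wy} and are familiar from message passing algorithms \cite{BLM,JP}.

The new point is that the innovations span a Hilbert space in which the limit is a deterministic Navier--Stokes equation. By homogeneity, the pointwise size of its solution equals its energy, and this gives global well-posedness. In the same space, sweeping is a sum of free creation and annihilation operators, whose role for linear stochastic equations was found by Frisch and Bourret \cite{FB}. We prove a smoothing estimate for this operator in the spirit of Kato \cite{Ka}, by an argument related to subordination in free probability \cite{Bi}. It lowers Onsager's exponent from $1/3$ to $1/4$.

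\section{Outline of model and main results}
Let $d\ge2$, let $\TT^d=(\R/2\pi\Z)^d$ carry the normalized Lebesgue measure, and let $\nu>0$. Velocity fields have zero spatial mean, and their wave vectors range over $\Z^d\setminus\{0\}$. We write $\PP$ for the Leray projector and $\PP_k$ for the orthogonal projection onto $k^\perp$. Repeated vector indices are summed.

Consider $N$ divergence-free fields $U=(U_\alpha)_{\alpha\le N}$ such that
\begin{equation}\label{model}
\partial_tU_\alpha+\sum_{\beta,\gamma=1}^N\varphi_{\alpha\beta\gamma}\,\PP\big[(U_\beta\cdot\nabla)U_\gamma\big]=\nu\Delta U_\alpha .
\end{equation}
The couplings are symmetric and Gaussian, as in \cite{FLB}, and do not depend on time:
\[
\varphi_{\alpha_1\alpha_2\alpha_3}=\frac1{\sqrt6\,N}\sum_{\pi\in S_3}J_{\alpha_{\pi(1)}\alpha_{\pi(2)}\alpha_{\pi(3)}},\qquad J_{\alpha\beta\gamma}\ \text{i.i.d. }\mathcal N(0,1).
\]
The initial fields $U_\alpha(0)$ are i.i.d., independent of $\varphi$, real, centered, Gaussian and divergence-free, with a translation invariant law. Their Fourier coefficients have covariance matrices $C_k^0$, and we assume only that
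\[
E_0:=\sum_k\tr C_k^0<\infty .
\]
Let $\|U\|_N^2=N^{-1}\sum_\alpha\|U_\alpha\|_{L^2}^2$. A \emph{Leray--Hopf solution} is a distributional solution of \eqref{model}, weakly continuous in $L^2$, which satisfies
\begin{equation}\label{LH}
\|U(t)\|_N^2+2\nu\int_0^t\|\nabla U(s)\|_N^2\,ds\le\|U(0)\|_N^2,\qquad t\ge0 .
\end{equation}
Since $\varphi$ is symmetric, the nonlinearity conserves energy and Leray's construction provides such solutions.

We now write the DIA equations. Define the symmetric vertex
\[
M_k(a,b)=-i\,\PP_k\big[(k\cdot a)b+(k\cdot b)a\big],\qquad M_k(a,b)^r=M_k^{r;jl}a^jb^l .
\]
The unknowns are $d\times d$ matrices $C_k(t,s)=C_k(s,t)^*$, for $t,s\ge0$, and $R_k(t,s)$, for $t\ge s\ge0$. From them we form
\begin{align}
F_k^{rr'}(t,s)&=\frac12\sum_{p+q=k}M_k^{r;jl}\,\overline{M_k^{r';j'l'}}\,C_p^{jj'}(t,s)\,C_q^{ll'}(t,s),\label{F}\\
\Lambda_k^{rr'}(t,s)&=-\sum_{p+q=k}M_k^{r;jl}\,R_p^{jj'}(t,s)\,M_p^{j';r'l'}\,C_q^{ll'}(t,s).\label{Lam}
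\end{align}
The equations are
\begin{align}
(\partial_t+\nu|k|^2)R_k(t,s)+\int_s^t\Lambda_k(t,r)R_k(r,s)\,dr&=0,\label{DR}\\
(\partial_t+\nu|k|^2)C_k(t,s)+\int_0^t\Lambda_k(t,r)C_k(r,s)\,dr&=\int_0^sF_k(t,r)R_k(s,r)^*\,dr,\label{DC}
\end{align}
with $R_k(s,s)=\PP_k$ and $C_k(0,0)=C_k^0$. By a \emph{solution} we mean continuous functions which satisfy these equations integrated in $t$, and for which
\begin{equation}\label{class}
\sum_k|C_k(t,s)|\qquad\text{and}\qquad\sup_k\big(1+|k|\sqrt{t-s}\big)|R_k(t,s)|
\end{equation}
are bounded on bounded time intervals. The energy is $E(t)=\sum_k\tr C_k(t,t)$.

Our first result identifies the limit.

\begin{theorem}\label{T1}\hspace{1em}
\begin{enumerate}[(i)]
\item The DIA equations have a unique solution, defined for all times. It satisfies
\[
E(t)+2\nu\int_0^t\sum_k|k|^2\tr C_k(s,s)\,ds=E_0 .
\]
\item There is a centered homogeneous Gaussian field $Z$, with paths in $C([0,\infty);L^2)$, such that $\Exp[\hat Z_k(t)\hat Z_k(s)^*]=C_k(t,s)$. It solves the linear non-Markovian system
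\begin{equation}\label{Lang}
(\partial_t+\nu|k|^2)\hat Z_k(t)+\int_0^t\Lambda_k(t,s)\hat Z_k(s)\,ds=\eta_k(t),
\end{equation}
where $\eta$ is Gaussian, independent of $Z(0)$, with covariance $F$.
\item For every $\delta>0$ there is $c>0$ such that the following holds for $N$ large. On an extension of the probability space there are i.i.d. copies $Z_\alpha$ of $Z$, with $Z_\alpha(0)=U_\alpha(0)$, such that with probability at least $1-e^{-cN}$ every Leray--Hopf solution satisfies
\[
\sup_{t\ge0}\frac1N\sum_{\alpha=1}^N\|U_\alpha(t)-Z_\alpha(t)\|_{L^2}^2\le\delta .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
Fix $k,t,s$. For almost every realization of the couplings and of the data, and for any choice of Leray--Hopf solutions,
\[
\frac1N\sum_\alpha\hat U_{\alpha,k}(t)\hat U_{\alpha,k}(s)^*\to C_k(t,s).
\]
\end{corollary}
\begin{proof}
Combine (iii), Cram\'er's theorem for the $Z_\alpha$, and the Borel--Cantelli lemma.
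\end{proof}

Our second result concerns the vanishing viscosity limit.

\begin{theorem}\label{T2}
Let $\sigma\in(1/4,1/2)$ and $A,m,T>0$. There is a constant $c=c(d,\sigma,A,m,T)$ with the following property. Suppose that $\nu\le1$ and that, for all $k$ and all $t\in[0,T]$, the solution of the DIA equations satisfies
\begin{equation}\label{hyp}
\tr C_k(t,t)\le A^2|k|^{-d-2\sigma},\qquad\sum_qC_q(t,t)\ge m\,\mathrm{Id}.
\end{equation}
Then
\begin{equation}\label{diss}
E(0)-E(T)\le c\,\nu^{(4\sigma-1)/(1+2\sigma)} .
\end{equation}
\end{theorem}

The first condition bounds the energy spectrum by a multiple of $k^{-1-2\sigma}$. Kraichnan's spectrum corresponds to $\sigma=1/4$ and Kolmogorov's to $\sigma=1/3$. The second condition says that the flow sweeps in every direction. It can be dropped under the discrete form of isotropy which is available on the torus.

\begin{corollary}\label{Ciso}
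Suppose that $E_0>0$ and $C^0_{Ok}=OC_k^0O^{\mathsf T}$ for all signed permutation matrices $O$. Then the first condition in \eqref{hyp} alone implies \eqref{diss}, with $c=c(d,\sigma,A,E_0,T)$. In particular, under a Kolmogorov bound which is uniform in $\nu$, the dissipated energy is $O(\nu^{1/5})$.
\end{corollary}
\begin{proof}
By uniqueness the symmetry persists, so $\sum_qC_q(t,t)=d^{-1}E(t)\,\mathrm{Id}$. Apply Theorem \ref{T2}, whose constant can be taken nondecreasing in $T$, up to the first time at which $E=E_0/2$. For $\nu$ small, \eqref{diss} shows that this time exceeds $T$. For the remaining $\nu$ the bound is trivial.
\end{proof}

\begin{remark}
Theorem \ref{T2} is one half of the $3/2$ law: a dissipation anomaly is incompatible with any steeper power-law bound. We do not prove that an anomaly occurs, nor that the exponent $1/4$ is optimal. The bound in \eqref{hyp} is imposed on each mode, which is stronger than the dyadic bound used in \cite{CCFS}. We treat only decaying flows and Gaussian couplings.
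\end{remark}

\section{Proof of Theorem \ref{T1}}
In Section \ref{Stree} we construct the space of innovations and solve a Navier--Stokes equation in it. In Section \ref{Sinn} we show that any finite part of this space is reproduced in $\R^N$ by the tensor $\varphi$. This gives a smooth approximate solution of \eqref{model}, which Section \ref{Sapp} compares with all Leray--Hopf solutions. In Section \ref{Schar} we identify the limit with the DIA.

\subsection{The space of innovations and the limit equation}\label{Stree}
Let $\cH_0$ be the real Gaussian Hilbert space generated by one initial field. Set $\mathcal K_0=\cH_0$ and $\mathcal K_{n+1}=\cH_0\oplus\mathrm{Sym}^2\mathcal K_n$. These spaces increase, and the completion $\cH$ of their union satisfies $\cH=\cH_0\oplus\mathrm{Sym}^2\cH$. The elements of $\cH_0$ are called \emph{leaves}. The vector
\[
V(x,y)=(x\otimes y+y\otimes x)/\sqrt2\in\cH
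\]
is called the \emph{parent} of the \emph{children} $x$ and $y$. It is orthogonal to the leaves, and
\begin{equation}\label{VV}
(V(x,y),V(x',y'))=(x,x')(y,y')+(x,y')(y,x').
\end{equation}
Define $W$ by $(W(x,y),z)=(x,V(y,z))$. Then
\begin{equation}\label{WV}
W(V(x,x'),y)=(x,y)x'+(x',y)x,\qquad W(x,y)=0\ \text{ for }x\in\cH_0 .
\end{equation}
Finally let
\[
\Phi(x,y)=V(x,y)+W(x,y)+W(y,x),\qquad\Theta(x,y,z)=(\Phi(x,y),z).
\]
The form $\Theta$ is symmetric, and $|\Phi(x,y)|\le3\sqrt2\,|x||y|$.

The translations of $\TT^d$ act isometrically on $\cH_0$. They extend to isometries $\tau_h$ of $\cH$ which preserve $V$, $W$ and $\Phi$. We extend all these maps multilinearly to the complexification $\cH_\C$, whose Hermitian product is $\langle x,y\rangle=(x,\bar y)$. Write $\tau_h=e^{ih\cdot\bk}$. We call $\bk$ the \emph{momentum} and denote its eigenspaces by $\cH^k$, $k\in\Z^d$. The maps $V$ and $W$ send $\cH^p\times\cH^q$ into $\cH^{p+q}$.

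The value of the initial field at $x=0$ defines an element $u(0)\in\cH_0^d$ with $|u(0)|^2=E_0$. The limit equation, for $u(t)\in\cH^d$, is
\begin{equation}\label{NS}
(\partial_t+\nu|\bk|^2)u=-i\,\PP_\bk\,\bk^l\,\Phi(u^l,u).
\end{equation}
The field $\tau_xu(t)$ then solves the Navier--Stokes equations with the product replaced by $\Phi$, and its norm does not depend on $x$.

\begin{lemma}\label{Lglobal}
Equation \eqref{NS} has a unique solution in $C([0,\infty);\cH^d)$. It satisfies
\[
|u(t)|^2+2\nu\int_0^t\big||\bk|u(s)\big|^2ds=E_0,\qquad|u(t)|^2\le E_0e^{-2\nu t}.
\]
Its components $u_k\in(\cH^k)^d$ vanish for $k=0$, are $C^1$ in time, satisfy $k\cdot u_k=0$, and solve
\begin{equation}\label{modes}
(\partial_t+\nu|k|^2)u_k=\sum_{p+q=k}M_k^{\cdot;jl}\Big[\tfrac12V(u_p^j,u_q^l)+W(u_p^j,u_q^l)\Big].
\end{equation}
\end{lemma}
\begin{proof}
Since $\Phi$ is bounded and $|k|e^{-\nu t|k|^2}\le(\nu t)^{-1/2}$, Duhamel's formula defines a contraction on a time interval which depends only on $\nu$ and $|u(0)|$. The solution solves a heat equation whose source is the divergence of a bounded function. Hence $|\bk|u$ is square integrable in time and the usual energy equality holds. Its nonlinear term is a multiple of $\Theta(u^l,u^j,\bk^lu^j)$. By translation invariance,
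\[
\Theta(\bk^lu^l,u^j,u^j)+2\Theta(u^l,u^j,\bk^lu^j)=0,
\]
and $\bk^lu^l=0$. So the nonlinear term vanishes, $|u|$ decreases, and the solution is global. The other statements follow by projecting onto $\cH^k$ and using $|k|\ge1$.
\end{proof}

\subsection{The innovations of the coupling tensor}\label{Sinn}
On $\R^N$ let $(x,y)_N=N^{-1}x\cdot y$, and set
\[
\Phi_N(x,y)_\alpha=\sum_{\beta,\gamma}\varphi_{\alpha\beta\gamma}x_\beta y_\gamma,\qquad\Theta_N(x,y,z)=(\Phi_N(x,y),z)_N .
\]
From the definition of $\varphi$,
\begin{equation}\label{cov}
\Exp\big[\Theta_N(x_1,x_2,x_3)\Theta_N(y_1,y_2,y_3)\big]=\frac1N\sum_{\pi\in S_3}\prod_{j=1}^3(x_j,y_{\pi(j)})_N .
\end{equation}
The norm of $\Theta_N$ is at most twice its maximum over a $1/6$-net of the unit sphere, and there is such a net with at most $13^N$ points. A union bound gives a universal constant $K_1$ such that, with probability at least $1-e^{-N}$,
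\begin{equation}\label{inj}
|\Phi_N(x,y)|_N\le K_1|x|_N|y|_N\quad\text{for all }x,y\in\R^N .
\end{equation}

Fix $n$, and start from the leaves with momenta $|k|\le n$. Let $\cG_n$ and $\cG_n'$ be the real spaces obtained from them after $n$ and $n+1$ steps of the construction of $\cH$. They are finite dimensional and translation invariant, and $\Phi(\cG_n,\cG_n)\subset\cG_n'$. The orthogonal projections $P_n$ onto $\cG_n$ increase to the identity.

Choose an orthonormal basis $e_1,\dots,e_D$ of $\cG_n'$ as follows. The leaves come first. Every other vector is
\[
e_j=V(e_a,e_b)/\sqrt{1+\delta_{ab}},\qquad a\le b<j,
\]
and we then write $j=[a,b]$. Each pair of basis vectors of $\cG_n$ occurs exactly once. A leaf $e_j$ is a linear functional of the initial field. Evaluated on the $N$ copies, it gives a standard Gaussian vector $g_j\in\R^N$.

\begin{lemma}\label{Linn}
Let $N>D$. On an extension of the probability space, these vectors can be completed to i.i.d. standard Gaussian vectors $g_1,\dots,g_D$, independent of the coordinates of the data orthogonal to $\cG_n$. Moreover there is a random isometry $\iota:\cG_n'\to(\R^N,|\cdot|_N)$ with the following property. For each $\varepsilon>0$ there is $c>0$ such that, for $N$ large, with probability at least $1-e^{-cN}$,
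\begin{equation}\label{embed}
\max_{j\le D}|\iota e_j-g_j|_N\le\varepsilon,\qquad|\Phi_N(\iota x,\iota y)-\iota\Phi(x,y)|_N\le\varepsilon|x||y|\quad(x,y\in\cG_n).
\end{equation}
\end{lemma}
\begin{proof}
{\bf Step 1: Revealing the tensor.}
We define $f_j=\iota e_j$ by induction. For the leaves, apply the Gram--Schmidt procedure to the $g_j$. At step $j=[a,b]$, reveal the vector $\Phi_N(f_a,f_b)$. Let $Q_j$ be the projection onto the span of $f_1,\dots,f_{j-1}$, and set
\[
y_j=\frac{(1-Q_j)\Phi_N(f_a,f_b)}{\sqrt{1+\delta_{ab}}},\qquad f_j=\frac{y_j}{|y_j|_N},\qquad g_j=y_j+Q_j\tilde g_j,
\]
where $\tilde g_j$ is a new independent standard Gaussian vector.

Each step observes linear functionals of $\varphi$ which are chosen from the earlier observations. Conditionally on these observations, functionals which are orthogonal to all the observed ones for the covariance \eqref{cov} keep their original Gaussian law. This applies to $\Theta_N(f_a,f_b,z)$ when $Q_jz=0$, because the pair $\{a,b\}$ is new. Hence $y_j$ is conditionally a standard Gaussian vector of the range of $1-Q_j$. It follows that $g_j$ is standard Gaussian and independent of the past. Also $|y_j|_N-1$ and $|f_j-g_j|_N$ are smaller than any fixed number, except with exponentially small probability.

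{\bf Step 2: The coefficients.}
Consider three indices, repetitions allowed, among which at least one pair is revealed. Let $\{a,b\}$ be the first such pair, revealed at step $j$, and let $r$ be the third index. There are three cases.
\begin{itemize}
\item If $r=j$, then $\Theta_N(f_a,f_b,f_r)=\sqrt{1+\delta_{ab}}\,|y_j|_N$, while $\Theta(e_a,e_b,e_r)=\sqrt{1+\delta_{ab}}$.
\item If $r>j$, then $\Theta_N(f_a,f_b,f_r)=0$.
\item If $r<j$, then $\Theta_N(f_a,f_b,f_r)$ is orthogonal to everything observed before step $j$. It is therefore conditionally centered Gaussian, with variance at most $6/N$.
\end{itemize}
In the last two cases $\Theta(e_a,e_b,e_r)=0$. Indeed $r\ne[a,b]$, and $a=[b,r]$ or $b=[a,r]$ would mean that another pair was revealed earlier.

For $e_a,e_b\in\cG_n$, the vector $\Phi_N(f_a,f_b)$ lies in the span of $f_1,\dots,f_D$, with coefficients $\Theta_N(f_a,f_b,f_r)$. The number of coefficients does not depend on $N$, and \eqref{embed} follows.
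\end{proof}

\subsection{Exponentially good approximation: proof of Theorem \ref{T1}(iii)}\label{Sapp}
{\bf Step 1: The Gaussian fields.}
Complete $(e_j)_{j\le D}$ to an orthonormal basis of $\cH$ made of leaves and of vectors orthogonal to $\cH_0$. To each new leaf associate the vector $g_j$ given by the data. To each other new vector associate an independent standard Gaussian vector $g_j$. The maps $\mathcal J_\alpha:e_j\mapsto g_{j,\alpha}$ are independent isometries onto Gaussian spaces. Set
\[
Z_\alpha(t,x)=\mathcal J_\alpha\tau_xu(t).
\]
These fields are i.i.d., their law does not depend on $n$, and $Z_\alpha(0)=U_\alpha(0)$. Each solves a Stokes equation whose source is the divergence of a function in $L^2((0,\infty)\times\TT^d)$. Hence it has a version in $C([0,\infty);L^2)$.

Write $\Phi(u,u)$ for the matrix $(\Phi(u^l,u^j))_{l,j}$. The energy estimate for the Stokes equation bounds $\sup_t\|Z_\alpha-\mathcal J_\alpha\tau_xP_nu\|_{L^2}^2$ by
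\[
\|\mathcal J_\alpha\tau_x(1-P_n)u(0)\|_{L^2}^2+\frac1{2\nu}\int_0^\infty\|\mathcal J_\alpha\tau_x(1-P_n)\Phi(u,u)\|_{L^2}^2\,dt .
\]
These variables are i.i.d. squared norms of Gaussian vectors, so they have exponential moments. Their mean $\varepsilon_n$ tends to $0$ by dominated convergence. Let
\[
Y(t,x)=\iota\,\tau_xP_nu(t)\in(\R^N)^d .
\]
By Cram\'er's theorem and \eqref{embed}, except with exponentially small probability,
\begin{equation}\label{ZY}
\sup_{t\ge0}\|Z(t)-Y(t)\|_N\le\delta_1:=\sqrt{\varepsilon_n+\varepsilon}+\varepsilon\sqrt{DE_0}.
\end{equation}

{\bf Step 2: $Y$ is an approximate solution.}
The field $Y$ is a divergence-free trigonometric polynomial in $x$, it is $C^1$ in $t$, and $|Y(t,x)|_N\le|u(t)|$ at every point. It solves
\[
\partial_tY-\nu\Delta Y+\PP\,\partial_l\Phi_N(Y^l,Y)=\PP\,\partial_l\varrho^l,\qquad\varrho=\Phi_N(Y,Y)-\iota\tau_xP_n\Phi(u,u).
\]
On the event \eqref{embed},
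\[
|\varrho(t,x)|_N\le\varepsilon|u(t)|^2+r_n(t),\qquad r_n=|\Phi(P_nu,P_nu)-P_n\Phi(u,u)| .
\]
By Lemma \ref{Lglobal} and dominated convergence, $\int_0^\infty r_n^2\,dt\to0$.

{\bf Step 3: Weak--strong stability.}
Let $U$ be any Leray--Hopf solution and $w=U-Y$. Combine \eqref{LH}, the weak equation of $U$ tested against $Y$, and the equation of $Y$. The form $\int\Theta_N(a^l,\partial_lb^j,c^j)\,dx$ is antisymmetric in $(b,c)$ when $a$ is divergence-free, so we obtain
\[
\|w(t)\|_N^2+2\nu\int_0^t\|\nabla w\|_N^2\le\|w(0)\|_N^2+2\int_0^t\!\!\int\Big[\Theta_N(w^l,\partial_lw^j,Y^j)+(\varrho^{lj},\partial_lw^j)_N\Big].
\]
On the event \eqref{inj}, the space integral is at most $(K_1|u|\,\|w\|_N+\|\varrho\|_N)\|\nabla w\|_N$. The inequalities of Young and Gronwall give
\[
\sup_{t\ge0}\|w(t)\|_N^2\le\Big(\delta_1^2+\frac1\nu\int_0^\infty\|\varrho\|_N^2\,dt\Big)\exp\Big(\frac{K_1^2E_0}{2\nu^2}\Big).
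\]
Choose $n$ large and then $\varepsilon$ small. Together with \eqref{ZY}, this proves (iii).\qed

\subsection{Characterization of the limit: proof of Theorem \ref{T1}(i)--(ii)}\label{Schar}
Set $C_k^{jl}(t,s)=\langle u_k^j(t),u_k^l(s)\rangle$. This is the covariance of $Z$, and $\sum_k|C_k(t,s)|\le E_0$. We need two facts about Volterra equations, proved in Appendix \ref{AV}.

\begin{lemma}\label{Lvolt}
(a) For this $C$, equations \eqref{Lam} and \eqref{DR} have a global solution $R$ which satisfies the bound in \eqref{class}.
(b) The DIA equations have at most one solution.
\end{lemma}

Write the right hand side of \eqref{modes} as $\eta_k+\mathcal A_k(u)$, where
\[
\eta_k=\frac12\sum_{p+q=k}M_k^{\cdot;jl}V(u_p^j,u_q^l),\qquad\mathcal A_k(x)=\sum_{p+q=k}M_k^{\cdot;jl}W(x_p^j,u_q^l).
\]
The vector $\eta_k$ is orthogonal to the leaves, and \eqref{VV} gives $\langle\eta_k^r(t),\eta_k^{r'}(s)\rangle=F_k^{rr'}(t,s)$. Define
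\[
\tilde u_k(t)=R_k(t,0)u_k(0)+\int_0^tR_k(t,s)\eta_k(s)\,ds .
\]
This is locally bounded in $\cH^d$, by \eqref{class} and the bound on $\sum_k|k|^{-2}|\eta_k|^2$. It solves \eqref{Lang} with values in $\cH_\C^d$. By \eqref{WV} and the symmetry of $M_p$,
\[
W\big(\eta_p^{j'}(s),u_q^l(t)\big)=M_p^{j';rl'}\,C_q^{ll'}(t,s)\,u_{p+q}^r(s),\qquad W\big(u_p^{j'}(0),u_q^l(t)\big)=0 .
\]
Therefore $\mathcal A_k(\tilde u)(t)=-\int_0^t\Lambda_k(t,s)u_k(s)\,ds$. The difference $z=u-\tilde u$ then satisfies $z(0)=0$ and
\[
(\partial_t+\nu|k|^2)z_k=\mathcal A_k(z)-\int_0^t\Lambda_k(t,s)z_k(s)\,ds .
\]
On bounded time intervals $|\Lambda_k(t,s)|\le c|k|(t-s)^{-1/2}$, and the $\ell^2$ norm of $(\mathcal A_k(z)/|k|)_k$ is at most $c|z|$. Duhamel's formula gives
\[
|z(t)|\le c\int_0^t(t-s)^{-1/2}\sup_{r\le s}|z(r)|\,ds,
\]
so $z=0$.

Thus $u$ solves \eqref{Lang}. Taking the scalar product of this equation with $u_k(s)=\tilde u_k(s)$ gives \eqref{DC}. With Lemmas \ref{Lglobal} and \ref{Lvolt}(b), this proves (i). Applying $\mathcal J_\alpha$ proves (ii).\qed

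\section{Proof of Theorem \ref{T2}}
The energy flux is a sum of terms $(x,V(y,z))$, and such a term involves only the part of $x$ whose children are those of $V(y,z)$. We show that this part is small. Once created, it is carried away by sweeping, which attaches children of low momentum to it at a rate proportional to its own momentum. Section \ref{Sbil} states the resulting bound. Section \ref{Ssweep} proves a smoothing estimate for the sweeping operator, Section \ref{Sboot} applies it to $u$, and Section \ref{Sflux} estimates the flux.

Throughout, $\lesssim$ hides constants which depend only on $d,\sigma,A,m,T$. Unless otherwise stated, $\|\cdot\|$ is the norm of $L^2(0,T)$ with values in the relevant Hilbert space.

\subsection{The main estimate}\label{Sbil}
The letters $\lambda,\rho$ denote dyadic numbers $\ge1$, and $\mu$ denotes a dyadic number $\ge1/2$. Let $u_{[\rho]}$ be the sum of the $u_k$ with $\rho/2<|k|\le\rho$. By \eqref{hyp}, for $t\le T$,
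\begin{equation}\label{size}
|u_k|\le A|k|^{-d/2-\sigma},\qquad|u_{[\rho]}|\lesssim\rho^{-\sigma}.
\end{equation}
Let $H_\mu$ be the orthogonal projection onto the closed span of the $V(\cH^p,\cH^q)$ with $|p|,|q|>\mu$. It commutes with $\bk$ and decreases with $\mu$. Set
\[
B(\lambda,\mu)=\|H_\mu u_{[\lambda]}\|,\qquad\omega(\lambda,\mu)=\min(\lambda,\mu)^{-\sigma}+\sqrt{\nu\lambda}.
\]

\begin{proposition}\label{Pmain}
For all $\lambda$ and $\mu$, $B(\lambda,\mu)\lesssim\lambda^{-\sigma}\omega(\lambda,\mu)$.
\end{proposition}

The factor $\omega$ is the gain over the trivial bound. We shall use the following bilinear estimates, which need no smoothness of the symbol.

\begin{lemma}\label{Lbil}
Let $x,y\in\cH_\C^d$, and let $c(p,q)$ be a bounded family of tensors acting on the vector indices. Then
\begin{align}
\Big|\sum_{p,q}c(p,q)V(x_p,y_q)\Big|^2&\lesssim\sum_{p,q}|c(p,q)|^2|x_p|^2|y_q|^2,\label{bV}\\
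\Big|\sum_{p,q}c(p,q)W(x_p,y_q)\Big|^2&\lesssim|x|^2\sup_k\sum_q|c(k-q,q)|^2|y_q|^2 .\label{bW}
\end{align}
If $c(p,q)$ vanishes unless $|q|>\mu$ and $|p+q|>\mu$, then $x$ may be replaced by $H_\mu x$ on the right of \eqref{bW}.
\end{lemma}
\begin{proof}
By \eqref{VV}, the terms in \eqref{bV} which belong to different unordered pairs $\{p,q\}$ are orthogonal. For \eqref{bW}, pair the sum with a vector $z$. The result is the pairing of $x$ with $\sum_{k,q}c(k-q,q)V(y_q,z_{-k})$, to which \eqref{bV} applies. Under the support condition, this vector is in the range of $H_\mu$.
\end{proof}

\subsection{The sweeping operator}\label{Ssweep}
By \eqref{hyp} and \eqref{size}, there is $K_0\lesssim1$ such that, for all $k\in\R^d$ and $t\le T$,
\begin{equation}\label{nondeg}
\sum_{|q|\le K_0}|k\cdot u_q(t)|^2\ge\frac m2|k|^2 .
\end{equation}
By \eqref{NS} and $\nu\le1$, we also have $|\partial_tu_q|\lesssim1$ for $|q|\le K_0$.

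Fix $\lambda,\mu$ with $K_0\le\mu\le\lambda/32$. Let $\cL=\bigoplus_{|q|\le\mu}\cH^q$, and consider the Fock space
\[
\cF=\bigoplus_{n\ge0}\cF_n,\qquad\cF_n=\cL^{\otimes n}\otimes H_\mu\cH_\C .
\]
On $\cF$, the symbol $\bk$ denotes the total momentum. We use three kinds of projections:
\begin{itemize}
\item $Q_0$ projects onto $\cF_0$;
\item for $\rho\le\mu$, $Q_\rho$ projects onto the words of $\bigoplus_{n\ge1}\cF_n$ whose leftmost factor has momentum $\rho/2<|q|\le\rho$;
\item $\Pi$ projects onto the total momenta $\lambda/8\le|k|\le4\lambda$.
\end{itemize}
For $x\in\cL$ let $\ell(x)\xi=x\otimes\xi$. The sweeping field is $v(t)=\sum_{|q|\le\mu}u_q(t)$; for $t>T$ we freeze it at its value at time $T$. Let $\vartheta(k)$ be the nearest point to $k$ in the ball of radius $8\lambda$, and define
\[
L_+=\frac i2\big(\ell(v^l)\vartheta^l(\bk)+\vartheta^l(\bk)\ell(v^l)\big),\qquad L=L_+-L_+^* .
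\]
The operator $L(t)$ is skew-adjoint and has norm $\lesssim\lambda$. Since $v$ is divergence-free,
\begin{equation}\label{LPi}
L\,\Pi=i\big(\ell(v^l)+\ell(v^l)^*\big)\bk^l\,\Pi .
\end{equation}

\begin{lemma}\label{Lsweep}
There is $\Gamma_0\lesssim1$ with the following property. Let $X=\Pi X$ satisfy $X(0)=0$ and
\[
\partial_tX+LX=\cE_0+\sum_{\rho\le\mu}\cE_\rho+\cE'\quad\text{on }[0,T],
\]
where $\cE_0=\Pi Q_0\cE_0$ and $\cE_\rho=\Pi Q_\rho\cE_\rho$. Then, for all $\Gamma\ge\Gamma_0$,
\[
\|Q_0X\|\lesssim\frac{\|\cE_0\|}\lambda+\frac1{\sqrt{\Gamma\lambda}}\Big(\sum_{\rho\le\mu}\rho^{-\sigma}\|\cE_\rho\|+\|\cE'\|+\Gamma\|X\|\Big).
\]
\end{lemma}
\begin{proof}
In this proof, norms and scalar products are those of $L^2(0,\infty)$.

{\bf Step 1: The damped response.}
Let $\cF^\circ=\bigoplus_{n\ge0}\cL^{\otimes n}$, with vacuum $\Omega$. Let $L_k$ be the operator $L$ on $\cF^\circ$ when the vacuum is given momentum $k$. Since $\vartheta$ is $1$-Lipschitz, the operator norm of $L_{k+q}-L_k$ is $\lesssim|q|$.

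For $f\in L^2(0,\infty)$, let $\psi_k[f]$ be the solution of
\[
(\partial_t+\Gamma+L_k)\psi=f\,\Omega,\qquad\psi(0)=0,
\]
and let $G_kf$ be its component along $\Omega$. We extend these definitions to vector-valued $f$ by tensoring with the identity. Because $L_k$ is skew-adjoint,
\begin{equation}\label{energy}
\re\langle f,G_kf\rangle=\Gamma\|\psi_k[f]\|^2\ge\Gamma\|G_kf\|^2 .
\end{equation}
In particular $G_k$ is bounded and injective. By the Lumer--Phillips theorem, $-G_k^{-1}$ generates a semigroup whose norm at time $s$ is at most $e^{-\Gamma s}$.

{\bf Step 2: We prove that $\|G_k\|\lesssim1/\lambda$ for $\lambda/8\le|k|\le4\lambda$.}
Let $y=G_kf$. The orthogonal complement of $\Omega$ is $\bigoplus_q\cF^\circ\otimes\cH^q$, and the compression of $L_k$ to it is $\bigoplus_qL_{k+q}\otimes\mathrm{Id}$. Let $\xi_q(t)\in\cH^q$ be the components of $L_+\Omega$. Then
\[
\psi_k[f]=y\,\Omega-\bigoplus_{|q|\le\mu}\psi_{k+q}[y\,\xi_q].
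\]
For $|q|\le K_0$ we have $\xi_q=ik\cdot u_q$, so $|\xi_q|+|\partial_t\xi_q|\lesssim\lambda$. With $\phi=\psi_k[y]$,
\[
(\partial_t+\Gamma+L_{k+q})(\phi\otimes\xi_q)=y\,\Omega\otimes\xi_q+\phi\otimes\partial_t\xi_q+(L_{k+q}-L_k)\phi\otimes\xi_q .
\]
The inverse of the operator on the left has norm at most $1/\Gamma$. Hence
\[
\|\psi_{k+q}[y\,\xi_q]-\phi\otimes\xi_q\|\lesssim\lambda\|\phi\|/\Gamma .
\]
By \eqref{nondeg}, $\sum_{|q|\le K_0}\|\phi\otimes\xi_q\|^2\gtrsim\lambda^2\|\phi\|^2$. So there are $\Gamma_0\lesssim1$ and $a\gtrsim\lambda$ such that $\|\psi_k[f]\|\ge a\|\phi\|$ for $\Gamma\ge\Gamma_0$. Applying \eqref{energy} to $f$ and to $y$, we get
\begin{equation}\label{accr}
\re\langle G_k^{-1}y,y\rangle\ge a^2\re\langle y,G_ky\rangle\quad\text{for all $y$ in the range of }G_k .
\end{equation}
Now let $y_s=e^{-sG_k^{-1}}y$. By \eqref{accr},
\[
\frac d{ds}\big(\|y_s\|^2-a^2\|G_ky_s\|^2\big)=-2\re\langle G_k^{-1}y_s,y_s\rangle+2a^2\re\langle y_s,G_ky_s\rangle\le0 .
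\]
The quantity being differentiated tends to $0$ as $s\to\infty$, so it is nonnegative at $s=0$. The range of $G_k$ is dense, and therefore $\|G_k\|\le1/a$.

{\bf Step 3: Duality.}
Let $g=\Pi Q_0g$ have norm $1$ and vanish after time $T$. Let $\zeta=\sum_n\zeta_n$, $\zeta_n\in\cF_n$, be the solution of $(-\partial_t+\Gamma-L)\zeta=g$ which vanishes after time $T$. Integration by parts gives
\begin{equation}\label{dual}
\langle X,g\rangle=\Big\langle\cE_0+\sum_\rho\cE_\rho+\cE'+\Gamma X,\ \zeta\Big\rangle .
\end{equation}
For each $n$ we have $\bigoplus_{n'\ge n}\cF_{n'}=\cF^\circ\otimes\cF_n$. The compression of $L$ to this space acts as $L_k\otimes\mathrm{Id}$ above the vectors of $\cF_n$ with momentum $k$. Let $G$ act on the time variable as $G_k$ on the vectors of total momentum $k$. Then
\[
\zeta_0=G^*g,\qquad\zeta_n=G^*L_+\zeta_{n-1}\quad(n\ge1).
\]
Step 2 gives $\|\zeta_0\|\lesssim1/\lambda$. The energy inequality for $\zeta$ gives $\Gamma\|\zeta\|^2\le\re\langle g,\zeta_0\rangle\lesssim1/\lambda$. Finally $G^*$ commutes with $\Pi$ and $Q_\rho$, and $Q_\rho L_+$ has norm $\lesssim\lambda\rho^{-\sigma}$ by \eqref{size}. Hence $\|\Pi Q_\rho\zeta\|\lesssim\rho^{-\sigma}\|\zeta\|$. We insert these three bounds into \eqref{dual} and take the supremum over $g$.
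\end{proof}

\subsection{Proof of Proposition \ref{Pmain}}\label{Sboot}
Let
\[
S=\sup_{\lambda,\mu}\frac{B(\lambda,\mu)}{\lambda^{-\sigma}\omega(\lambda,\mu)} .
\]
This is finite because $\omega\ge\sqrt\nu$. We shall prove that $S\lesssim\sqrt{1+S}$, which implies $S\lesssim1$.

Choose a dyadic $\mu_0\ge K_0$, $\mu_0\lesssim1$, such that $\mu_0^{1-2\sigma}\ge\Gamma_0$. If $\min(\mu,\lambda/32)<\mu_0$, then $\omega\gtrsim1$ and the ratio is $\lesssim1$ by \eqref{size}. If $\mu>\lambda/32$, replacing $\mu$ by $\lambda/32$ increases $B$ and changes $\omega$ by a bounded factor. We may therefore assume that $\mu_0\le\mu\le\lambda/32$. We write $\omega=\omega(\lambda,\mu)$.

{\bf Step 1: Lifting the solution to $\cF$.}
Define $I:\cF\to\cH_\C$ on words whose factors have definite momenta by
\[
I(x_n\otimes\dots\otimes x_1\otimes x_0)=V(x_n,V(x_{n-1},\dots V(x_1,x_0)\dots))
\]
if all the suffixes $x_j\otimes\dots\otimes x_0$, $0\le j\le n$, have momentum larger than $\mu$ in norm. Set $I=0$ on the other words. In each $V$ of this formula exactly one child has momentum at most $\mu$, whereas both children of $x_0$ have momentum larger than $\mu$. So \eqref{VV} shows that $I$ is a partial isometry. It commutes with $\bk$.

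Let $x\in\cL$ be real, and let $y\in\cH_\C$ have momenta larger than $2\mu$. Pairing with words and using \eqref{VV}, we find
\begin{equation}\label{lift}
I^*V(x,y)=\ell(x)I^*y,\qquad I^*W(y,x)=\ell(x)^*I^*y,\qquad Q_0I^*y=H_\mu y .
\end{equation}
The first identity extends linearly to complex $x$.

Let $\chi_k\in[0,1]$ be a function of $|k|$ which equals $1$ on $[\lambda/2,\lambda]$, vanishes outside $[\lambda/4,2\lambda]$, and has Lipschitz constant $4/\lambda$. Set $X=I^*\chi_\bk u$. Then
\[
X=\Pi X,\qquad\|X\|\lesssim\lambda^{-\sigma},\qquad B(\lambda,\mu)\le\|Q_0X\| .
\]
Moreover $X(0)=0$, because $u(0)$ consists of leaves.

{\bf Step 2: The equation for $X$.}
Let $k=p+q$ with $|q|\le\mu$, and let $a\in p^\perp$. When $|k|$ is of order $\lambda$, we have $k\cdot a=q\cdot a$ and $|\PP_ka-a|\lesssim|q||a|/\lambda$. Also $|\chi_k-\chi_p|\le4|q|/\lambda$. Hence
\begin{equation}\label{comm}
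\chi_kM_k(a,b)=-i\chi_p\,(k\cdot b)\,a+c(p,q)(a,b),\qquad|c(p,q)|\lesssim|q| ,
\end{equation}
and $c(p,q)$ vanishes unless $|p|$ and $|k|$ lie in $[\lambda/8,4\lambda]$.

Multiply \eqref{modes} by $\chi_k$, sum over $k$, and apply $I^*$. We use \eqref{comm} in the terms $V(u_p,u_q)$ and $W(u_p,u_q)$ with $|q|\le\mu$. By symmetry, the terms $V$ with one low child appear twice, which removes their factor $1/2$. Since $k\cdot u_q=p\cdot u_q$, the leading term of \eqref{comm} contributes exactly $-LX$, by \eqref{lift} and \eqref{LPi}. So $X$ satisfies the equation of Lemma \ref{Lsweep}, with the following sources.
\begin{itemize}
\item $\cE_0$ collects the terms $V(u_p,u_q)$ with $|p|,|q|>\mu$. One of $|p|,|q|$ is at least $\lambda/8$, so \eqref{bV} gives $\|\cE_0\|\lesssim\lambda^{1-\sigma}\mu^{-\sigma}$.
\item $\cE_\rho$ collects the terms $c(p,q)V(u_p,u_q)$ with $\rho/2<|q|\le\rho$, for $\rho\le\mu$. It is in the range of $\Pi Q_\rho$ by \eqref{lift}, and $\|\cE_\rho\|\lesssim\rho^{1-\sigma}\lambda^{-\sigma}$.
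\item $\cE'$ collects the viscous term and the remaining terms $W(u_p,u_q)$.
\end{itemize}
Since $\sigma<1/2$ and $\mu\le\lambda$,
\begin{equation}\label{Erho}
\sum_{\rho\le\mu}\rho^{-\sigma}\|\cE_\rho\|\lesssim\mu^{1-2\sigma}\lambda^{-\sigma}\le\lambda^{1-\sigma}\omega^2 .
\end{equation}

{\bf Step 3: We prove that $\|\cE'\|\lesssim(1+S)\lambda^{1-\sigma}\omega^2$.}
The viscous term is $\lesssim\nu\lambda^{2-\sigma}\le\lambda^{1-\sigma}\omega^2$. We divide the other terms into three groups and apply \eqref{bW} to each.

(a) \emph{Terms with $|q|\le\lambda/8$.} Let $\rho/2<|q|\le\rho$. The symbol is $\lesssim\rho$ if $\rho\le\mu$, by \eqref{comm}, and it is $\lesssim\lambda$ otherwise. In both cases $|p|$ is of order $\lambda$, and $|q|$ and $|k|$ exceed $\rho/2$. So $u_p$ may be replaced by $H_{\rho/2}u_p$. These terms contribute at most a constant times
\[
S\lambda^{-\sigma}\Big[\sum_{\rho\le\mu}\rho^{1-\sigma}\big(\rho^{-\sigma}+\sqrt{\nu\lambda}\big)+\sum_{\rho>\mu}\lambda\rho^{-\sigma}\big(\rho^{-\sigma}+\sqrt{\nu\lambda}\big)\Big]\lesssim S\lambda^{1-\sigma}\omega^2 .
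\]

In the other two groups $|q|>\lambda/8$ and $|k|\ge\lambda/4$, so $u_p$ may be replaced by $H_{\lambda/8}u_p$. We now let $\rho$ be the shell of $p$, that is $\rho/2<|p|\le\rho$.

(b) \emph{Terms with $|q|>\lambda/8$ and $\rho\le8\lambda$.} For fixed $k$ there are $\lesssim\rho^d$ values of $q$, and each has $|u_q|^2\lesssim\lambda^{-d-2\sigma}$. This is where the bound on individual modes is used. Since $d/2>2\sigma$, the contribution is at most a constant times
\[
\sum_{\rho\le8\lambda}\lambda\Big(\frac\rho\lambda\Big)^{d/2}\lambda^{-\sigma}\,S\rho^{-\sigma}\big(\rho^{-\sigma}+\sqrt{\nu\rho}\big)\lesssim S\lambda^{1-2\sigma}\big(\lambda^{-\sigma}+\sqrt{\nu\lambda}\big)\le S\lambda^{1-\sigma}\omega^2 .
\]

(c) \emph{Terms with $\rho>8\lambda$.} Here $|q|$ is of order $\rho$. Since $2\sigma>1/2$, the contribution is at most a constant times
\[
\sum_{\rho>8\lambda}\lambda\rho^{-\sigma}\,S\rho^{-\sigma}\big(\lambda^{-\sigma}+\sqrt{\nu\rho}\big)\lesssim S\lambda^{1-2\sigma}\big(\lambda^{-\sigma}+\sqrt{\nu\lambda}\big)\le S\lambda^{1-\sigma}\omega^2 .
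\]

{\bf Step 4: Conclusion.}
Take $\Gamma=(1+S)\lambda\omega^2$. It is at least $\lambda^{1-2\sigma}\ge\Gamma_0$. Apply Lemma \ref{Lsweep} to each of the $d$ components of $X$. With \eqref{Erho} and Step 3,
\[
B(\lambda,\mu)\lesssim\lambda^{-\sigma}\mu^{-\sigma}+\frac{\Gamma\lambda^{-\sigma}}{\sqrt{\Gamma\lambda}}\lesssim\sqrt{1+S}\;\lambda^{-\sigma}\omega .
\]
Taking the supremum gives $S\lesssim\sqrt{1+S}$.\qed

\subsection{The energy flux}\label{Sflux}
Let $K\ge1$. Let $h_k\in[0,1]$ be a $K^{-1}$-Lipschitz function of $|k|$ which equals $1$ for $|k|\le K$ and $0$ for $|k|\ge2K$. Set $E_K=\sum_kh_k|u_k|^2$. By \eqref{size}, $|E-E_K|\lesssim K^{-2\sigma}$, and the viscous term in $dE_K/dt$ is $\lesssim\nu K^{2-2\sigma}$.

For $k+p+q=0$ and $a\in k^\perp$, $b\in p^\perp$, $c\in q^\perp$, let
\[
n_k=i\big[(k\cdot b)(a\cdot c)+(k\cdot c)(a\cdot b)\big],
\]
and define $n_p$ and $n_q$ by cyclic permutation. These trilinear forms satisfy $n_k+n_p+n_q=0$. By \eqref{modes} and the symmetry of $\Theta$, the nonlinear term in $dE_K/dt$ is
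\begin{equation}\label{flux}
\frac13\sum_{k+p+q=0}(h_kn_k+h_pn_p+h_qn_q)\,\Theta(u_k,u_p,u_q),
\end{equation}
where the forms act on the vector indices.

By symmetry it suffices to consider $|q|\le|p|\le|k|$. The coefficient in \eqref{flux} equals $(h_k-h_p)n_k+(h_q-h_p)n_q$. It vanishes unless $|k|>K$ and $|q|<2K$. Its first term vanishes unless $|k|<4K$, and $|h_k-h_p|\le|q|/K$. So the coefficient is $\lesssim|q|$.

Group the triples according to $\rho/2<|q|\le\rho$ and $\lambda/2<|k|\le\lambda$, so that $\rho<4K$, $\lambda>K$, $\rho\le\lambda$ and $|p|>\lambda/4$. The form $\Theta$ is a sum of three terms, according to which argument is the parent. In each of them both children have momentum larger than $\rho/2$, so the parent may be projected by $H_{\rho/2}$. By \eqref{bV} and Proposition \ref{Pmain}, the time integral of the group is at most a constant times
\[
\rho\Big[\lambda^{-2\sigma}B(\rho,\tfrac\rho2)+\rho^{-\sigma}\lambda^{-\sigma}\big(B(\lambda,\tfrac\rho2)+B(\tfrac\lambda2,\tfrac\rho2)\big)\Big]\lesssim\rho^{1-\sigma}\lambda^{-2\sigma}\big(\rho^{-\sigma}+\sqrt{\nu\lambda}\big).
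\]
Since $1/4<\sigma<1/2$, we can sum over $\rho<4K$ and $\lambda>K$. We obtain
\[
E(0)-E(T)\lesssim K^{-2\sigma}+\nu K^{2-2\sigma}+K^{1-4\sigma}+K^{1-3\sigma}\sqrt{\nu K}.
\]
For $K=\nu^{-1/(1+2\sigma)}$, each term is at most $K^{1-4\sigma}$. This is \eqref{diss}, and Theorem \ref{T2} is proved.\qed

\appendix
\section{Proof of Lemma \ref{Lvolt}}\label{AV}
We write $*$ for the composition of Volterra kernels, and we set $R_k^{(0)}(t,s)=e^{-\nu|k|^2(t-s)}\PP_k$. Equation \eqref{DR} is equivalent to
\begin{equation}\label{mildR}
R_k=R_k^{(0)}-R_k^{(0)}*\Lambda_k*R_k .
\end{equation}

{\bf Proof of (a).}
For fixed $C$, the kernel $\Lambda=\Lambda[R]$ is linear in $R$, and
\[
|\Lambda_k[R](t,s)|\le cE_0|k|\sup_p|p|\,|R_p(t,s)| .
\]
Define
\[
R_k^{(n+1)}=-\sum_{a+b=n}R_k^{(0)}*\Lambda_k[R^{(a)}]*R_k^{(b)} .
\]
Let $g(\tau)=(\nu\tau)^{-1/2}$, so that $|k||R_k^{(0)}(t,s)|\le g(t-s)$. By induction,
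\[
|k|\,|R_k^{(n)}(t,s)|\le\mathrm{Cat}_n\,(cE_0)^n\,g^{*(2n+1)}(t-s),
\]
where $\mathrm{Cat}_n\le4^n$ is the Catalan number. In terms of Euler's Gamma function,
\[
g^{*j}(\tau)=(\pi/\nu)^{j/2}\,\tau^{j/2-1}/\Gamma(j/2).
\]
Hence $\sum_{n\ge1}|k||R_k^{(n)}|$ converges uniformly in $k$ and on bounded time intervals. The sum $R=\sum_{n\ge0}R^{(n)}$ is continuous, solves \eqref{mildR}, and satisfies the bound in \eqref{class}.

{\bf Proof of (b).}
For any solution, variation of constants in \eqref{DC} gives
\begin{equation}\label{mildC}
C_k(t,s)=R_k(t,0)C_k^0R_k(s,0)^*+\int_0^t\!\!\int_0^sR_k(t,r)F_k(r,r')R_k(s,r')^*\,dr'\,dr .
\end{equation}
Suppose that two solutions agree for times up to $t_0$, and let $t_0+h\le T$. Write $\delta$ for the difference between the two solutions and set, with suprema over times up to $t_0+h$,
\[
y=\sup\sum_k|\delta C_k(t,s)|,\qquad z=\sup\ \sup_k\big(1+|k|\sqrt{t-s}\big)|\delta R_k(t,s)| .
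\]
The constants below depend on $T$, $\nu$ and the bounds in \eqref{class}, but not on $t_0$ or $h$.

We have $|\Lambda_k(r,r')|\le c|k|(r-r')^{-1/2}$ and $|\delta\Lambda_k(r,r')|\le c(y+z)|k|(r-r')^{-1/2}$. Therefore $|\delta(\Lambda_k*R_k)(r,s)|\le c(y+z)$, and this difference vanishes for $r\le t_0$. Since
\[
\int_{t_0}^te^{-\nu|k|^2(t-r)}\,dr\le\frac{\sqrt{h/\nu}}{|k|},
\]
equation \eqref{mildR} gives $z\le c\sqrt h\,(y+z)$.

Next, $\sum_k|k|^{-2}|F_k|\le c$ and $\sum_k|k|^{-2}|\delta F_k|\le cy$. Moreover $\delta F_k(r,r')$ vanishes unless $\max(r,r')>t_0$. So \eqref{mildC} gives $y\le cz+c\sqrt h\,y$.

For $h$ small, these two inequalities force $y=z=0$. Starting from $t_0=0$, finitely many steps cover $[0,T]$.\qed

\end{document}
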